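# Constrained colorful Carathéodory theorems and a counterexample to the Bárány–Larman conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Blagojević, Karasev and Zsigri proved a colorful Carathéodory theorem with constraints and deduced a constrained Tverberg theorem for every number r of parts. We strengthen their theorem, and then determine exactly for which r the principal Tverberg constraints can be imposed in all dimensions. In particular, we disprove the Bárány–Larman conjecture: it holds in every dimension if and only if r or r+1 is prime. For point sets, the optimal colored Tverberg theorem holds in every dimension if and only if r is prime.

## 1. Introduction

Finite sets in a join are regarded as 0-dimensional complexes, and K[W] denotes an induced subcomplex. A complex is *c-acyclic* if its reduced homology over a fixed field vanishes in degrees −1,…,c.

A *Tverberg r-partition* of a point set consists of r disjoint subsets whose convex hulls have a common point. For colored points it is *rainbow* if no part contains two points of one color.

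### Known results

**Carathéodory constraints.** Let U₁,…,U_{d+1} ⊂ ℝ^d be finite color classes, each with 0 in its convex hull. Blagojević [B] proved that if L ⊆ U₁∗U₂ is a connected spanning graph, then some face of L∗U₃∗⋯∗U_{d+1} has 0 in its convex hull. Blagojević, Karasev and Zsigri [BKZ, Theorem 1.7] proved this for oriented matroids, using a homological criterion based on work of Kalai–Meshulam and Holmsen.

Bludov and Polyanskii [BP] extended the geometric theorem to higher-dimensional spanning trees and, more generally, to *admissible* complexes L ⊆ U₁∗⋯∗U_k. These are the (k−2)-acyclic complexes for which L[W] is (k−3)-acyclic whenever W meets all k classes.

**Tverberg constraints.** A graph on (d+1)(r−1)+1 vertices is a *Tverberg graph* if every placement of its vertices in ℝ^d has a Tverberg r-partition with no edge inside a part. For every r ≥ 3, the constrained Carathéodory theorem shows that a single edge is a Tverberg graph [B, BKZ].

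M. and P. Blagojević [BB1, BB2] extended this to many graphs. Their examples include disjoint unions of cliques of size at most (q+1)/2 and of stars with at most q−2 leaves, where q is the largest prime power dividing r.

Three stronger statements are known under arithmetic conditions.

- **The Bárány–Larman conjecture** [BL] says that any d+1 color classes of r points in ℝ^d have a rainbow Tverberg r-partition. It is known for d ≤ 2 [BL], for r+1 prime [BMZ], and for r prime [So]. The other cases are listed as open in [So, BB2]. So is the question whether some sufficiently large total number of points suffices when each class has at least r points [BB2].
- **The optimal colored Tverberg theorem** [BMZ] says that, for r prime, any (d+1)(r−1)+1 points with color classes of size at most r−1 have a rainbow Tverberg r-partition. Soberón [So] found a computer-assisted counterexample for r = 4.
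- **Hell's theorem** [H] implies that, for prime powers r ≥ 3, disjoint unions of stars with at most r−2 leaves each are Tverberg graphs.

### New results

Call a set of elements of an oriented matroid *free* if it contains no positive circuit. For vectors, this means that its convex hull misses 0.

**Theorem 1.** Let d ≥ 1, let 𝒪 be an oriented matroid of rank at most d on V, and let K₀ ⊆ K be simplicial complexes on the ground set V. Suppose that

1. K₀[V∖σ] is (d−2)-acyclic for every free set σ, and
2. the map $\tilde H_{d-1}(K_0)\to\tilde H_{d-1}(K)$ is zero.

Then some face of K contains a positive circuit.

**Corollary 2.** Let U₁,…,U_{d+1} ⊆ V be disjoint sets, each containing a positive circuit. Let 2 ≤ k ≤ d+1 and L₀ ⊆ L ⊆ U₁∗⋯∗U_k. Suppose that L₀[W] is (k−3)-acyclic whenever W meets U₁,…,U_k, and that $\tilde H_{k-2}(L_0)\to\tilde H_{k-2}(L)$ is zero. Then some face of L∗U_{k+1}∗⋯∗U_{d+1} contains a positive circuit.

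The case L₀ = L contains the constrained theorems of [B, BKZ, BP] quoted above. In Section 2 we show that the improvement is strict, and that it gives a necessary and sufficient condition for k = 2.

Our main result gives the limits of the Tverberg application.

**Theorem 3.** Let r ≥ 4 and s = t+1−r. Assume one of the following:

- (i) t = r−1, and r is composite;
- (ii) t = r, and both r and r+1 are composite;
- (iii) t ≥ r, s²+s < r, and none of r,…,t+1 is a prime power.

Then for every e ≥ 1 and all sufficiently large d, there are d+e color classes of t points each in ℝ^d with no rainbow Tverberg r-partition.

**Corollary 4.** Let r ≥ 2.

- (a) The Bárány–Larman conjecture holds for r in every dimension if and only if r or r+1 is prime. Otherwise, for all large d, it fails even if one class may be arbitrarily large, so no finite total number of points suffices.
- (b) The optimal colored Tverberg theorem holds for point sets in every dimension if and only if r is prime.
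- (c) Let t(d,r) be the least t such that any d+1 classes of t points in ℝ^d have a rainbow Tverberg r-partition. Then t(d,r)−r is unbounded. For a set of integers r of density one, t(d,r) = p−1 for all large d, where p is the least prime greater than r.

Thus the conjecture fails for r = 8, 9, 14, 15, 20, 21, …, and the bound t(d,r) ≤ p−1 of [BMZ] is attained for almost all r.

**Theorem 5.** Let r ≥ 3. All disjoint unions of stars with at most r−2 leaves each are Tverberg graphs, in every dimension, if and only if r is a prime power.

The "if" directions in Corollary 4 and Theorem 5 are the cited results. Our dimensions are large and not explicit. Small cases such as r = 8, d = 3 remain open.

**The idea.** An equivariant test map sees r points at once, whereas a map on a complex sees only one. We add color classes and coordinates, in equal numbers, so that a common image point records order statistics of its r preimages. With classes of size r, this record locates the preimages among at most r+1 candidates. Equivariant maps for r+1 and r points then separate them (Section 5). Section 4 constructs these equivariant maps. Further classes and coordinates make the resulting map affine (Section 3).

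The pigeonhole arguments are related to the constraint method of Gromov and of Blagojević–Frick–Ziegler [BFZ]. The use of null-homotopic equivariant maps follows an idea in [AKS].

## 2. The Carathéodory theorem

**Proof of Theorem 1.** Suppose that every face of K is free. Taking σ = ∅ shows that K₀ is (d−2)-acyclic. In particular it has a vertex, which is not a loop. Hence the rank n of 𝒪 satisfies 1 ≤ n ≤ d.

We use the topological representation theorem, in the form reviewed in [BKZ, §4]. The sphere S = S^{n−1} has a regular cell decomposition indexed by the nonzero covectors Φ. The closed cell D_Φ is the union of the cells Ψ ≤ Φ. Let B_v be the union of the open cells with Φ(v) = +. A nonempty set σ is free exactly when B(σ) = ⋂_{v∈σ}B_v is nonempty, and then B(σ) is an open ball.

Apply the acyclic carrier theorem to the barycentric subdivision of K, with the carrier

$$(\sigma_0\subset\dots\subset\sigma_i)\mapsto B(\sigma_0).$$

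This gives an augmentation-preserving chain map g from the chains of K to the singular chains of S. It sends chains of K[W] into ⋃_{v∈W}B_v.

Each set Φ⁻ = {v : Φ(v) = −} is free, because −Φ is a covector. By hypothesis 1 and dim S ≤ d−1, there is an augmentation-preserving chain map φ from the barycentric subdivision of S to K₀, carried by

$$(\Phi_0<\dots<\Phi_i)\mapsto K_0[V\setminus\Phi_0^-].$$

If v ∉ Φ₀⁻, then B_v misses $D_{-\Phi_0}$. So gφ is carried by

$$(\Phi_0<\dots<\Phi_i)\mapsto S\setminus D_{-\Phi_0}.$$

This carrier is acyclic, since its values are complements of embedded closed balls in a sphere. It also carries the identity: the simplex lies in $D_{\Phi_i}$, which misses $D_{-\Phi_i}\supseteq D_{-\Phi_0}$.

Hence gφ induces the identity on $\tilde H_{n-1}(S)\ne0$. But this map factors through $\tilde H_{n-1}(K_0)\to\tilde H_{n-1}(K)$, which is zero by hypothesis 1 if n < d and by hypothesis 2 if n = d. This is a contradiction. ∎

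**Proof of Corollary 2.** Let K₀ and K be the joins of L₀ and L with U_{k+1}∗⋯∗U_{d+1}. The complement of a free set meets every U_i. Both hypotheses of Theorem 1 now follow from the Künneth formula for joins and its naturality. ∎

**The exact condition for two classes.** Let |U₁|, |U₂| ≥ 2, and let L ⊆ U₁∗U₂ contain all vertices. The conclusion of Corollary 2 holds for all d and all configurations if and only if some component of L contains U₁ or U₂.

For sufficiency, take that component as L₀. Conversely, suppose there is no such component. Let P be a component containing an edge, or one vertex from each class if L has no edges. Both P and its complement meet both classes. Sending P to 1 and its complement to −1 gives a counterexample in ℝ.

**An example beyond admissible complexes.** Take

$$U_1=\{u_1,u_2,u_3\},\quad U_2=\{v_0,\dots,v_3\},\quad U_3=\{w_0,\dots,w_3\}.$$

Obtain L from their join by forbidding the six edges u_iv_i and u_iw_i, and put L₀ = U₂∗U₃. The cycles v₀w₀v_iw_j generate H₁(L₀). Each is coned off in L by a vertex u_l with l ∉ {i,j}. So Corollary 2 applies.

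However, no admissible J ⊆ U₁∗U₂∗U₃ has all its triangles in L. Since H₁(J) = 0, an edge of such a J that lies in no triangle lies on no cycle. There are three cases.

- *All eleven elements are vertices of J.* Connectivity of J[{u₁,v₁,w₁}] gives a forbidden edge in J, say u₁v₁. It lies on a cycle, because J[{u₁,v₀,w₀}] and J[{u₂,v₁,w₀}] are connected.
- *Two classes contain non-vertices x and y.* Every z in the third class is a vertex, since J[{x,y,z}] is nonempty. Then J[{x,y,z,z′}] is disconnected for distinct z, z′ in that class.
- *Exactly one class contains a non-vertex.* The other two classes span a complete bipartite graph in J. If one of them is U₁, a forbidden edge lies on a cycle. Otherwise we may assume that u₃ is a non-vertex, and then v₁w₂ lies on a cycle and in no triangle.

Each case is a contradiction.

## 3. From continuous maps to affine maps

From now on, points of a finite complex K are probability vectors on its vertices, and ‖·‖ is the ℓ₁-norm. Vectors are *disjoint* if their supports are disjoint. Two points of K are disjoint exactly when their distance is 2. The *cone of K* consists of the nonnegative vectors supported on faces.

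Let Conf_b(K) be the compact space of ordered b-tuples of pairwise disjoint points of K. An *almost r-embedding* is a continuous map K → ℝ^d that is nonconstant on every tuple in Conf_r(K). Write y₊ = max(y,0).

**Proposition 6.** Let 1 ≤ a, a′ ≤ r−2, and let Γ be the disjoint union of two simplices with a and a′ vertices. Suppose that dim K ≥ 1 and that K has an almost r-embedding f in ℝ^d. Then, for all large M, the complex $K*\Gamma^{*M}$ has an almost r-embedding in ℝ^{d+M} that is affine on every face.

**Proof.** By compactness there is η > 0 such that f maps every tuple in Conf_r(K) to a set of diameter greater than 4η.

*Subdivision.* Starting from K₀ = K, obtain K_l from K_{l−1} by stellar subdivision at the midpoint of a longest edge, in the Euclidean metric. Every new edge is at most √3/2 times as long as the bisected one, so the mesh tends to zero. For all large M, the piecewise linear interpolation f_M of f on K_M is within η of f.

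Let $\lambda_y^l$ be the barycentric coordinate of the vertex y of K_l, extended homogeneously to the cone of K. If step l bisects uv at o, then

$$\lambda_u^l=(\lambda_u^{l-1}-\lambda_v^{l-1})_+,\qquad
\lambda_v^l=(\lambda_v^{l-1}-\lambda_u^{l-1})_+,$$

$$\lambda_o^l=\lambda_u^{l-1}+\lambda_v^{l-1}-\lambda_u^l-\lambda_v^l,$$

and the other coordinates are unchanged. If $\lambda_y^l(x)>0$, then supp y ⊆ supp x. So each $\lambda_y^l$ is positive on at most one member of a disjoint family.

*Linear forms.* For z in the cone of $K*\Gamma^{*M}$, let x be its component in the cone of K. Let $w_l^+,w_l^-$ be its total weights on the two simplices of the l-th copy of Γ. Thus $w_l^+w_l^-=0$.

Define linear forms in z by $L_y^0=x_y$ and, with u, v, o as in step l,

$$L_u^l=w_l^+,\qquad L_v^l=w_l^-,\qquad L_o^l=L_u^{l-1}+L_v^{l-1}-w_l^+-w_l^-.$$

For all other y put $L_y^l=L_y^{l-1}$. Finally, put

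$$E_l=L_u^{l-1}-L_v^{l-1}-w_l^++w_l^-.$$

*Claim.* If z₁,…,z_r are pairwise disjoint and every E_l is constant on them, then $L_y^l(z_j)=\lambda_y^l(x_j)$ for all l, y, j.

We use induction on l. Suppose that the common value of E_l is positive. At least r−1 of the vectors have $L_u^{l-1}=0$, and each of these must have $w_l^->0$. This is impossible, because the corresponding simplex has at most r−2 vertices. A negative value is excluded symmetrically. Hence

$$w_l^+-w_l^-=\lambda_u^{l-1}-\lambda_v^{l-1}.$$

Together with $w_l^+w_l^-=0$, this gives $w_l^+=\lambda_u^l$ and $w_l^-=\lambda_v^l$. The claim follows.

*The affine map.* Choose κ > 0 with κM < 1 and κM·max|f_M| ≤ η. Put

$$P(z)=\sum_yL_y^M(z)f(y),\qquad h(z)=\|x\|+\kappa\sum_l(w_l^++w_l^-).$$

The form h is linear on the cone and positive on every vertex. Send each vertex ξ to

$$(P,E_1,\dots,E_M)(\xi)/h(\xi)\in\mathbb R^{d+M},$$

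and extend affinely over faces.

Suppose that r disjoint points have the same image. Rescaling their coefficients gives disjoint vectors z₁,…,z_r with h(z_j) = 1 on which P and all E_l are constant. By the claim, $w_l^++w_l^-\le\|x_j\|\le1$ at z_j, so 1−κM ≤ ‖x_j‖ ≤ 1. The claim also gives

$$P(z_j)=\|x_j\|\,f_M(x_j/\|x_j\|).$$

Thus all the points f(x_j/‖x_j‖) lie within 2η of one point, contrary to the choice of η. ∎

**Proof of Theorem 5.** For prime powers, apply [H]. If r is not a prime power, then for some d the simplex K with (d+1)(r−1)+1 vertices has an almost r-embedding in ℝ^d. This is the counterexample to the topological Tverberg conjecture, due to work of Özaydin, Mabillard–Wagner, Gromov and Blagojević–Frick–Ziegler [MW, BFZ].

Apply Proposition 6 with a = 1 and a′ = r−2. The complex $K*\Gamma^{*M}$ has (d+M+1)(r−1)+1 vertices. Its faces are the independent sets of a graph consisting of M stars with r−2 leaves and some isolated vertices. That graph is not a Tverberg graph. ∎

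## 4. Equivariant maps

Let G be the symmetric group on b letters and W = {y ∈ ℝ^b : Σy_j = 0}. A point of the unit sphere S(W^m) is a b-tuple of vectors in ℝ^m that are not all equal. The group G permutes the entries of tuples.

**Proposition 7.** Let b be composite, and let either t = b−1 or t = b ≥ 8. For all large m there is a G-equivariant map

$$\operatorname{Conf}_b([t]^{*(m+2)})\to S(W^m).$$

The case t = b−1 is closely related to the obstruction calculation in [BMZ].

**Proof.** Let Δ be the chessboard complex with t rows and b columns. Its faces are the placements of non-attacking rooks, and G permutes the columns.

If t = b−1, put Y = Δ. If t = b, collapse every facet of Δ through the free face obtained by removing its rook in row 1, and call the result Y. The group acts freely on facets, so the collapses can be chosen equivariantly.

In both cases Δ retracts equivariantly onto Y, and dim Y = b−2. Each top simplex of Y has exactly one empty column, so G acts freely on the set of top simplices.

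Recording the occupied columns defines an equivariant simplicial map h from Y to the boundary of the simplex on [b], which we identify with S(W). Orient the top simplices of Y so that h preserves orientation. Put H = H^{b−2}(Y;ℤ), and let α ∈ H be the pullback of the orientation class. For every column j, the class α is represented by the indicator cochain of the top simplices with empty column j.

**Step 1: α ∈ pH for every prime p dividing b.**

In top degree, H/pH = H^{b−2}(Y;𝔽_p). It therefore suffices to show that D = α(z) vanishes for every top-dimensional 𝔽_p-cycle z.

For t = b−1, the cycle condition says that the coefficient of z is unchanged when a rook moves to the empty column. These moves connect all placements, so all coefficients are equal. Then D is (b−1)! times this coefficient, which is zero because p < b.

Now let t = b. Write a (b−2)-simplex of Δ as (π,j), where π is a bijection from columns to rows and the rook in column j has been removed. Extend z by zero, so that z(π,j) = 0 when π(j) = 1. For π′ = π∘(j j′), the cycle condition is

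$$z(\pi,j)+z(\pi',j)=z(\pi,j')+z(\pi',j').\tag{1}$$

Also, D = Σ_π z(π,j) for every j.

Put q = p if p is odd, and q = 4 if p = 2. Partition the rows arbitrarily into sets R₁, R₂, R₃ of sizes

$$k_1=k_2=q-1,\qquad k_3=b-2q+2\ge2.$$

Neither k₂ nor k₃ is congruent to 1 modulo q. By Lucas' theorem, $\binom n{q-1}$ is divisible by p unless n ≡ −1 (mod q). Hence

$$\binom{k_1+k_a-1}{k_1}\equiv0\pmod p\qquad(a=2,3).\tag{2}$$

For an ordered partition P = (P₁,P₂,P₃) of the columns with these sizes, let Z(P,j) be the sum of z(π,j) over all π with π(P_a) = R_a for a = 1,2,3.

Summing (1) with j and j′ in the same block shows that Z(P,j) has a single value y_a(P) for j ∈ P_a. Summing (1) with j ∈ P₁ and j′ ∈ P_a, for a = 2 or 3, shows that y_a−y₁ is unchanged when j and j′ are exchanged. So y_a−y₁ depends only on the remaining block.

Fix a column j. Then

$$D=\sum_Py_1(P)+\sum_{a=2,3}\ \sum_{P:\,j\in P_a}(y_a-y_1)(P).$$

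In the inner sum, each choice of the remaining block occurs $\binom{k_1+k_a-1}{k_1}$ times. By (2), D = Σ_P y₁(P). Setting z_i = Σ_π z(π,π⁻¹(i)), we obtain

$$(q-1)D=\sum_P\sum_{j\in P_1}Z(P,j)=\sum_{i\in R_1}z_i.$$

This holds for every set R₁ of q−1 rows, so all the z_i are equal. Since z₁ = 0 and p does not divide q−1, we get D = 0.

**Step 2: a tensor power of α is a norm.**

Let G act on H by its natural action twisted by the sign character. This is the action induced by permuting our oriented basis cochains, and it fixes α. Use the diagonal action on tensor powers, and write N = Σ_{g∈G} g.

The class bα is represented by the sum of all top basis cochains. These are permuted freely, so bα = Nβ₀ for some β₀ ∈ H.

By Step 1, $\alpha^{\otimes b}$ is divisible by p^b for every prime p dividing b. Hence $\alpha^{\otimes b}=b\beta$ for some β. The class γ = b(β⊗β) is invariant, because b(gβ) = bβ gives

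$$g\gamma=(b\,g\beta)\otimes g\beta=\beta\otimes(b\,g\beta)=\gamma.$$

With n = 2b+1, it follows that

$$\alpha^{\otimes n}=\gamma\otimes b\alpha=N(\gamma\otimes\beta_0).\tag{3}$$

**Step 3: a null-homotopic equivariant map.**

The complex $Y^{*n}$ and the sphere S(W^n) have the same dimension. The top cohomology of $Y^{*n}$ is $H^{\otimes n}$, and $h^{*n}$ pulls the orientation class back to $\alpha^{\otimes n}$.

Changing a map inside a top simplex σ, relative to its boundary, can change this pullback by either sign of the basis class [σ]. Make the translated change in all the distinct simplices gσ. This preserves equivariance and changes the class by ±N[σ].

By (3), finitely many such changes give an equivariant map with pullback zero. By Hopf's classification theorem, that map is null-homotopic. Translating one null-homotopy by the elements of G extends it to an equivariant map

$$Y^{*n}*G\to S(W^n),$$

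where G is regarded as a discrete free orbit.

Take the join of b+1 copies of this map and further copies of h, and precompose with the retractions Δ → Y. For every m ≥ n(b+1), we obtain an equivariant map

$$\Delta^{*m}*G^{*(b+1)}\to S(W^m).\tag{4}$$

**Step 4: two extra classes.**

The space $X=\operatorname{Conf}_b([t]^{*2})$ is a free G-cell complex of dimension at most b. It therefore maps equivariantly to the (b−1)-connected complex $G^{*(b+1)}$.

For a tuple in $\operatorname{Conf}_b([t]^{*(m+2)})$, write x_j = (x′_j,x″_j), separating the first m classes from the last two. Placing the weights of x′_j in column j makes (x′₁,…,x′_b) a vector in the cone of $\Delta^{*m}$.

Map the tuple to the point of $\Delta^{*m}*X$ whose components are this vector, normalized, and (x″_j/‖x″_j‖)_j. Give these components join weights proportional to

$$\sum_j\|x_j'\|\qquad\text{and}\qquad\min_j\|x_j''\|.$$

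The weights never both vanish, and each component is defined whenever its weight is positive. So this map is continuous and equivariant. Composing it with $X\to G^{*(b+1)}$ and (4) proves the proposition. ∎

## 5. From equivariant maps to almost embeddings

In this section t = r−1+s, where s ≥ 0 and s²+s < r. Fix a finite complex Σ with Conf_r(Σ) ≠ ∅, and fix 0 < ε < 1/10. Call two points of Σ *near* if their distance is at most 4ε, and *far* if it is at least 2−4ε.

Let T ⊆ Σ×ℝ^M, and let F be a map on T. An *F-tuple of length b* is a list (x₁,c),…,(x_b,c) in T with the same c, the same value of F, and pairwise far points x_j. The *multiplicity* of F is the greatest length of an F-tuple.

**Proposition 8.** There are M and a compact set T ⊆ Σ×ℝ^M with the following properties.

- (a) If (x,c) and (x′,c) lie in T, then x and x′ are near or far.
- (b) Every map on T has multiplicity at most t+1.
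- (c) If some continuous F: T → ℝ^n has multiplicity less than r, then $\Sigma*[t]^{*M}$ has an almost r-embedding in ℝ^{M+n+2}.

**Proof.** Choose an ε/2-net X₁,…,X_M of Conf_r(Σ) in the maximum metric. Let g_v(x) be the distance from x to the set of entries of X_v. On the compact set

$$C=\{c\in[0,2]^M:\min_vc_v\le\varepsilon/2\},$$

define

$$\theta_v(c)=\frac{(\varepsilon-c_v)_+}{\sum_u(\varepsilon-c_u)_+}.$$

Choose a continuous χ: [0,∞) → [0,1] that equals 1 on [0,ε] and 0 on [2ε,∞). Put

$$\mu(x,c)=\sum_v\theta_v(c)\chi(g_v(x)),\qquad
T=\{(x,c)\in\Sigma\times C:\mu(x,c)\ge1-s/r\}.$$

(a) Since 1−s/r > 1/2, some v satisfies both g_v(x) < 2ε and g_v(x′) < 2ε. If x and x′ are this close to the same entry of X_v, they are near. Otherwise they are far.

(b) Let (x₁,c),…,(x_b,c) ∈ T, with the x_j pairwise far. Each entry of X_v is within 2ε of at most one x_j. Therefore

$$b(1-s/r)\le\sum_j\mu(x_j,c)\le r.$$

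The assumption s²+s < r gives b ≤ r²/(r−s) < r+s+1 = t+2.

(c) By Tietze's theorem, extend μ from Σ×C and F from T to bounded continuous maps on Σ×ℝ^M.

In each of the M new classes, call r−1 vertices positive and the other s negative. Write the Σ-component of a point $z\in\Sigma*[t]^{*M}$ as ρx, with ρ ≥ 0 and x ∈ Σ. The point z uses at most one vertex of class v. Let w_v be its weight on that vertex, taken with the sign of the vertex, and let w_v = 0 if it uses none. For ρ > 0 put

$$c_v=g_v(x)+w_v/\rho.$$

Define

$$f(z)=\Big(\rho,\ \big(\rho g_v(x)+w_v\big)_{v=1}^M,\ \rho\,\mu(x,c),\ \rho\,F(x,c)\Big).$$

At ρ = 0, all products with ρ are read as zero. Boundedness makes f continuous.

Suppose that pairwise disjoint points z₁,…,z_r have the same image. Then they have the same ρ. For each v, at most r−1 of them have w_v > 0, and at most s have w_v < 0.

If ρ = 0, they all have the same w_v, which must then be zero for every v. This is impossible for probability vectors.

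So ρ > 0, the points have the same c, and (x₁,…,x_r) ∈ Conf_r(Σ). The two sign counts give, for each v,

$$c_v\le\max_jg_v(x_j),\qquad \#\{j:g_v(x_j)\le c_v\}\ge r-s.\tag{5}$$

These inequalities and the net property show that c ∈ C.

If θ_v(c) > 0, then c_v < ε. By (5), χ(g_v(x_j)) = 1 for at least r−s indices j. Hence Σ_j μ(x_j,c) ≥ r−s. The r summands are equal, so every (x_j,c) lies in T. These points form an F-tuple of length r, a contradiction. ∎

The next lemma approximates a function of b points by a function of a single point of T.

**Lemma 9.** Let F: T → ℝ^n be continuous, with multiplicity at most b. Let ψ = (ψ₁,…,ψ_b): Σ^b → (ℝ^m)^b be equivariant. Suppose that each ψ_j changes by at most η when each argument moves by at most 5ε. Then there is a continuous F′: T → ℝ^m such that

$$|F'(x_j,c)-\psi_j(x_1,\dots,x_b)|\le\eta\qquad(1\le j\le b)\tag{6}$$

on every F-tuple of length b.

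**Proof.** Put Q(x,c) = (c,F(x,c)). For each y ∈ Q(T), we find a neighborhood O_y and a continuous map φ_y: Σ → ℝ^m that satisfies (6) on the tuples over O_y.

If Q⁻¹(y) contains no F-tuple of length b, then neither do nearby fibers. Indeed, T is compact and being far is a closed condition. In this case take φ_y = 0.

Otherwise choose such a tuple, with Σ-coordinates a₁,…,a_b. By the multiplicity bound and Proposition 8(a), the Σ-coordinate of every point of Q⁻¹(y) is near some a_i. By compactness, there is a neighborhood O_y over which all Σ-coordinates lie in the closed balls of radius 5ε about the a_i.

These balls are disjoint, and none contains two far points. Choose φ_y equal to ψ_i(a₁,…,a_b) on the i-th ball. An F-tuple of length b over O_y has exactly one point in each ball. Equivariance and the hypothesis on ψ give (6) for φ_y.

Finally, take a finite partition of unity (ω_y) on Q(T) subordinate to these neighborhoods, and put

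$$F'(x,c)=\sum_y\omega_y(Q(x,c))\,\varphi_y(x).$$

The weights are the same for all members of an F-tuple, so (6) follows by convexity. ∎

## 6. Proofs of Theorem 3 and Corollary 4

**Proof of Theorem 3.** In all three cases s²+s < r. We first construct an almost r-embedding of $[t]^{*(d_0+e)}$ in $\mathbb R^{d_0}$ for some d₀.

*Cases (i) and (ii).* In case (ii), r ≥ 8. So Proposition 7 applies, with one common m, to every b with r ≤ b ≤ t+1. Put

$$k=m+2+e,\qquad\Sigma=([t]^{*(m+2)})^{*k},\qquad\delta=\frac1{2k}.$$

For x ∈ Σ, let τ₁(x),…,τ_k(x) be the weights of its k components, and put τ₀ = 0.

For each b and i, consider the compact invariant set of tuples in Conf_b(Σ) with τ_i(x_j) ≥ δ for all j. Normalize their i-th components and apply the map of Proposition 7. By Tietze's theorem and averaging over the symmetric group, this extends to a continuous equivariant map

$$\psi^{b,i}:\Sigma^b\to(\mathbb R^m)^b.$$

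By compactness, we can choose η > 0 and then 0 < ε < 1/10 so that, for all b and i:

- ψ^{b,i} satisfies the continuity hypothesis of Lemma 9;
- the entries of ψ^{b,i}(x₁,…,x_b) form a set of diameter greater than 2η whenever the x_j are pairwise far and all τ_i(x_j) ≥ δ.

For the second property, note that limits of pairwise far tuples as ε → 0 are pairwise disjoint.

Take M and T from Proposition 8. Lemma 9 now gives the following statement.

> If a continuous F has multiplicity at most b, then for each i there is a continuous map F^{b,i}: T → ℝ^m that is nonconstant on every F-tuple of length b on which τ_i ≥ δ.

The map τ = (τ₁,…,τ_k) on T has multiplicity at most t+1. In case (ii), apply the statement to F = τ and b = r+1, and put

$$A_i=(\delta-\tau_{i-1})_+\,F^{r+1,i}\qquad(1\le i\le k).$$

On a τ-tuple of length r+1, let i be the first index with τ_i ≥ δ. Then τ_{i−1} < δ, so A_i is nonconstant on the tuple. Thus (τ,A) has multiplicity at most r. In case (i), the same bound holds with all A_i = 0.

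Next apply the statement to F = (τ,A) and b = r, and put

$$B_i=(\tau_i-\delta)_+\,F^{r,i}\qquad(1\le i\le k).$$

At every point some τ_i is at least 1/k > δ. So (τ,A,B) has multiplicity less than r.

The maps A and B can share coordinates. Set B₀ = A_{k+1} = 0 and

$$C_i=B_i+A_{i+1}\qquad(0\le i\le k).$$

If τ_i ≥ δ then A_{i+1} = 0, and otherwise B_i = 0. Hence (τ,C₀,…,C_k) determines (τ,A,B), and it too has multiplicity less than r.

Proposition 8(c) gives an almost r-embedding of a join of k(m+2)+M classes of size t, in dimension

$$d_0=M+k+(k+1)m+2.$$

The number of classes exceeds d₀ by k−m−2 = e, as required.

*Case (iii).* We use the following theorem of Avvakumov, Karasev and Skopenkov [AKS]. If b is not a prime power, then every finite complex with a free PL action of the symmetric group on b letters maps equivariantly to (ℝ²)^b minus its diagonal.

Take $\Sigma=[t]^{*(2s+4+e)}$. Apply this theorem to Conf_b(Σ) for the s+1 values b = r,…,t+1. Extend the maps equivariantly to Σ^b, and choose η, ε and T as above, without the conditions involving τ.

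Start with a constant map on T and apply Lemma 9 successively for b = t+1,t,…,r. Each step appends two coordinates and lowers the multiplicity bound by one. We obtain a map to ℝ^{2s+2} of multiplicity less than r. Proposition 8(c) gives the required almost r-embedding, with d₀ = M+2s+4.

*Passing to points.* In all three cases 2 ≤ t ≤ 2r−4, so t = a+a′ with 1 ≤ a, a′ ≤ r−2. Apply Proposition 6, and restrict each copy of Γ to its t vertices. For all large d this gives an affine almost r-embedding of $[t]^{*(d+e)}$ in ℝ^d.

The images of the vertices have no rainbow Tverberg r-partition. This property says that finitely many intersections of compact convex hulls are empty, so it survives small perturbations. The points can therefore be taken distinct and in general position. ∎

**Proof of Corollary 4.**

(a) The positive cases are [BMZ] and [So]. Suppose that r and r+1 are composite. For all large d, Theorem 3(ii) gives d classes of r points in ℝ^{d−2} with no rainbow Tverberg r-partition. Place them in ℝ^{d−2}×{(0,0)}. For any N ≥ r, add the class

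$$\{(0,1,i):1\le i\le N\}\subset\mathbb R^{d-2}\times\mathbb R^2.$$

Suppose that r disjoint rainbow sets have a common point in their convex hulls, with last coordinates (h,h′). If h > 0, each set contains the same new point, the one with i = h′/h. This contradicts disjointness. If h = 0, the new points have weight zero, which contradicts the choice of the first d classes.

(b) The positive case is [BMZ]. For composite r, use Theorem 3(i) with e = 2, and keep only one point of the last class.

(c) Prime powers have density zero, so there are arbitrarily long runs of non-prime-powers arbitrarily far out. Theorem 3(iii) then shows that t(d,r)−r is unbounded.

By Selberg's theorem on primes in almost all short intervals [Se], the integers r with p−r ≤ r^{1/3} have density one. Only O(x^{5/6}) integers up to x lie within x^{1/3} of a proper prime power. So, for a set of r of density one, p−r ≤ r^{1/3} and the interval [r,p−1] contains no prime power.

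Take a large such r. If p−1 > r, Theorem 3(iii) with t = p−2 gives t(d,r) ≥ p−1 for all large d. If p−1 = r, this is the trivial bound t(d,r) ≥ r. The reverse inequality follows from the Bárány–Larman statement for p−1 parts [BMZ], by discarding parts. ∎

## References

[AKS] S. Avvakumov, R. Karasev, A. Skopenkov, *Stronger counterexamples to the topological Tverberg conjecture*, Combinatorica 43 (2023); arXiv:1908.08731.

[B] P. V. M. Blagojević, *Colourful Carathéodory's theorem plus a constraint*, arXiv:2509.01000.

[BB1] M. Blagojević, P. V. M. Blagojević, *The number of Tverberg partitions beyond prime powers*, arXiv:2610.32086.

[BB2] M. Blagojević, P. V. M. Blagojević, *Tverberg graphs beyond prime powers*, arXiv:2611.41670.

[BFZ] P. V. M. Blagojević, F. Frick, G. M. Ziegler, *Barycenters of polytope skeleta and counterexamples to the topological Tverberg conjecture, via constraints*, J. Eur. Math. Soc. 21 (2019); arXiv:1510.07984.

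[BKZ] P. V. M. Blagojević, R. N. Karasev, B. Zsigri, *Cone and constrained colorful Carathéodory theorems*, arXiv:2607.06172.

[BL] I. Bárány, D. G. Larman, *A colored version of Tverberg's theorem*, J. London Math. Soc. (2) 45 (1992).

[BMZ] P. V. M. Blagojević, B. Matschke, G. M. Ziegler, *Optimal bounds for the colored Tverberg problem*, J. Eur. Math. Soc. 17 (2015), 739–754.

[BP] M. Bludov, A. Polyanskii, *Spanning k-trees and the colorful Carathéodory theorem*, arXiv:2607.01143.

[H] S. Hell, *Tverberg's theorem with constraints*, J. Combin. Theory Ser. A 115 (2008).

[MW] I. Mabillard, U. Wagner, *Eliminating higher-multiplicity intersections, I. A Whitney trick for Tverberg-type problems*, arXiv:1508.02349.

[Se] A. Selberg, *On the normal density of primes in small intervals, and the difference between consecutive primes*, Arch. Math. Naturvid. 47 (1943).

[So] P. Soberón, *The topological Bárány–Larman conjecture for prime numbers*, arXiv:2609.37876.
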